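\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Geh{\mathfrak{g}}
\def\G{\mathcal{G}}
\def\B{\mathfrak{B}}
\def\Jet{\mathcal{J}}
\def\O{\mathcal{O}}
\def\D{\mathcal{D}}
\def\Ham{\mathcal{H}}
\def\aff{\mathrm{aff}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\def\remark{{\noindent\em Remark:}}

\begin{document}

\title{Quantum moment maps for symplectic groupoids and\\
functoriality of Kontsevich star products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quantum moment maps with values in a Poisson manifold.
We show that the moment map of any proper Hamiltonian action of a
source-connected symplectic groupoid on a Poisson manifold deforms into a
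homomorphism between the Kontsevich star algebras. More generally, it is
enough that the second differentiable cohomology of the action groupoid
vanishes. It follows that deformation quantization is a functor, up to
inner automorphisms, on Poisson manifolds of strong proper type and
complete Poisson maps. We also obtain a structure theorem for star
products on closed symplectic leaves with compact isotropy.
\end{abstract}

\section{Introduction}

Deformation quantization \cite{BFFLS} replaces the functions on a Poisson
manifold $X$ by a noncommutative algebra $A_X=(C^\infty(X)[[\lambda]],*)$.
Kontsevich proved that this can be done for every $X$ \cite{K1}. The
corresponding problem for morphisms is much less understood. Given a
Poisson map $J:M\to P$, one asks for an algebra homomorphism
\begin{align}
\Phi=J^*+\lambda\Phi_1+\lambda^2\Phi_2+\cdots:\ A_P\longrightarrow A_M.
\label{eq:problem}
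\end{align}
Some hypothesis is necessary: Willwacher gave a counterexample in which
$M$ is a point \cite{Wi}.

When $P=\Geh^*$, a solution of (\ref{eq:problem}) is a quantum analogue of
the moment map. Such maps were studied by Xu \cite{Xu}. Hamachi showed that
they are differentiable, and deduced that the invariant star products on a
regular coadjoint orbit of a compact semisimple group are quotients of the
Gutt star algebra \cite{Ha}. For group actions on Poisson manifolds,
existence and classification were obtained by Esposito, Nest, Schnitzer
and Tsygan \cite{ENST}. All these works use a Lie group of symmetries and
a star product invariant under it.

For a nonlinear $P$, the symmetry generated by $J$ is an action of a
symplectic groupoid $\Gamma$ over $P$. This setting includes the complete
Poisson maps into integrable Poisson manifolds, and in particular
Lagrangian torus fibrations, Morita equivalences and inclusions of
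symplectic leaves. A groupoid does not act on tangent vectors, so
invariant connections and invariant star products are no longer available.
Lagrangian fibrations were treated in \cite{RY}, and obstructions for maps
between symplectic manifolds were studied in \cite{Bo}. The closest general
result is due to Cattaneo and Felder \cite{CF,Ca}: $J$ can be quantized when
the second cohomology of the Lie algebroid $J^*T^*P$ vanishes. That
cohomology is nonzero already for every action of a two-dimensional torus.
Xu asked whether Morita equivalences can be quantized \cite{Xu}; see also
Landsman's program of functorial quantization \cite{La}.

In this article we replace the cohomology of the algebroid by that of the
groupoid. Our main result, Theorem \ref{thm:main}, is that
\begin{align*}
H^2_d(\Gamma\ltimes M)=0\quad\Longrightarrow\quad
\text{(\ref{eq:problem}) has a solution for the Kontsevich star products.}
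\end{align*}
The hypothesis holds for {\em every proper action}. Neither $M$ nor $P$ has
to be symplectic or regular, $J$ need not have constant rank, and the
Poisson structures receive no corrections in $\lambda$.

The proof uses the jets of Lagrangian bisections of $\Gamma$, which act on
the jets of functions on both $P$ and $M$. The two actions are generated by
one Maurer--Cartan form, whose curvature is a scalar. The formality theorem
quantizes this form on each side without changing the scalar. The
difference of the two quantized forms is then a primitive of the
obstruction to (\ref{eq:problem}). We show that this primitive descends to
$\Gamma\ltimes M$ and that its periods are invariant under translations.
The obstruction is thus reduced to a groupoid cocycle, as in the van Est
argument of \cite{Cr}. The families of star products that we use are the
tight families of Kontsevich and \v Severa \cite{K2,Se}.

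As applications, we show that $P\mapsto A_P$ is a functor on the Poisson
manifolds of strong proper type of \cite{CFMT}. We quantize the possibly
singular orbit space $M/\Gamma$, which for free actions on symplectic
manifolds gives the quantum dual pairs that Xu asked for. Finally we extend
Hamachi's structure theorem from coadjoint orbits to symplectic leaves.

Section 2 recalls symplectic groupoids and the Kontsevich star product.
Section 3 contains the existence and uniqueness theorems, and Section 4 the
applications. Two auxiliary lemmas are proved in the Appendices.

\section{Preliminaries}

\subsection{Star products and jets}

Manifolds and groupoids are Hausdorff and second countable, and functions
are real valued. On a Poisson manifold $(X,\pi)$ we put $X_u=\{u,\cdot\}$.
A star product is an associative bidifferential deformation $*$ of the
product of $C^\infty(X)$, with unit $1$, such that
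\begin{align*}
\{u,v\}_*:=\lambda^{-1}(u*v-v*u)=\{u,v\}+O(\lambda).
\end{align*}

Let $\Jet_X$ be the bundle of infinite jets of functions on $X$. In local
coordinates its fibre is $\R[[w]]$, and the jet $ju$ of a function $u$ is
the Taylor series of $u(x+w)$. The canonical flat connection is
\begin{align}
D=d-\sum_i dx^i\wedge\partial/\partial w^i. \label{eq:D}
\end{align}
We use the same letter for its pull-backs, and write $a|_0$ for the value of
$a$ at $w=0$. Multidifferential operators, in particular $\{\ ,\ \}$ and
$*$, induce fibrewise operations on jets that are parallel for $D$.

If $b$ is a skew bilinear operation and $\alpha$ is a vector valued
$1$-form, then $b(\alpha\wedge\alpha)$ denotes the $2$-form
$(Y,Z)\mapsto b(\alpha(Y),\alpha(Z))$. The graded bracket
$\{\alpha,\alpha\}$ is thus equal to $2\{\alpha\wedge\alpha\}$.

\subsection{Hamiltonian actions of symplectic groupoids}

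We refer to \cite{CFM} for this subsection. Let $\Gamma$ be a symplectic
groupoid over $P$ with source $s$ and target $t$. We always assume that the
$s$-fibres are connected. Our convention is that $t$ is a Poisson map and
that $X_{t^*u}$ is the right-invariant vector field of the section $du$ of
the Lie algebroid $T^*P$.

\begin{defi}
A Hamiltonian $\Gamma$-space is a Poisson manifold $M$ with a Poisson map
$J:M\to P$ and an action of $\Gamma$ along $J$, such that $du$ acts by
$X_{J^*u}$ for any $u\in C^\infty(P)$.
\end{defi}

For example, $(P,\mathrm{id})$ and $(\Gamma,t)$ are Hamiltonian
$\Gamma$-spaces. A Poisson map $J$ is called complete if $X_{J^*u}$ is
complete whenever $X_u$ is. If the $s$-fibres of $\Gamma$ are simply
connected, every complete Poisson map into $P$ comes from a unique
Hamiltonian action.

We denote by $\G=\Gamma\ltimes M$ the action groupoid. Its arrows are the
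pairs $(g,m)$ with $s(g)=J(m)$, and $s(g,m)=m$, $t(g,m)=gm$. The action is
proper if $(s,t):\G\to M\times M$ is a proper map. The differentiable
cohomology $H^k_d(\G)$ is the cohomology of the smooth real valued groupoid
cochains.

\begin{thm}[\cite{Cr}]\label{thm:crainic}
If $\G$ is proper, then $H^k_d(\G)=0$ for all $k\geq1$.
\end{thm}

A section $\xi$ of $\Lambda^kJ^*TP$ is a skew multiderivation from
$C^\infty(P)$ to $C^\infty(M)$. It defines a right-invariant $k$-form
$\vec\xi$ along the $s$-fibres of $\G$ by
$\vec\xi(X_{t^*u_1},\ldots,X_{t^*u_k})=t^*\xi(u_1,\ldots,u_k)$, and every
right-invariant form arises in this way. Let $d_s$ be the differential along
the $s$-fibres. For $k=1$, the form $d_s\vec\xi$ corresponds to
\begin{align*}
(d_J\xi)(u,v)=\{J^*u,\xi(v)\}+\{\xi(u),J^*v\}-\xi(\{u,v\}).
\end{align*}

For $u\in C_c^\infty(P)$, the time one flow of $X_{t^*u}$ takes the units
to a Lagrangian bisection $\exp(du)$. It acts on any Hamiltonian
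$\Gamma$-space by the time one flow of $X_{J^*u}$. Let $\Ham$ be the group
generated by these bisections. It acts by Poisson diffeomorphisms, and it
is transitive on each $s$-fibre of $\Gamma$.

\subsection{Families of star products}

Let $\O$ be a bundle of formal power series algebras over a manifold $B$,
with maximal ideal $\mathfrak m$. A {\em splitting} is a linear section of
$\mathfrak m\to\mathfrak m/\mathfrak m^2$. It gives coordinates on the
fibres, up to linear transformations.

\begin{defi}[\cite{K2,Se}]
A Poisson family $(\pi,D,c)$ consists of a fibrewise Poisson bracket, a
connection $D$ that is a derivation of the product and the bracket, and
$c\in\Omega^2(B,\O)$ such that $D^2=\{c,\cdot\}$ and $Dc=0$.

A quantum family $(*,\D,C)$ consists of a fibrewise star product, a
connection $\D$ on $\O[[\lambda]]$ that is a derivation of $*$, and
$C\in\Omega^2(B,\O)[[\lambda]]$ such that $\D^2=\{C,\cdot\}_*$ and $\D C=0$.
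\end{defi}

The {\em shift} of a quantum family by $\alpha\in\Omega^1(B,\O)[[\lambda]]$
is the quantum family
\begin{align*}
(*,\ \D+\{\alpha,\cdot\}_*,\ C+\D\alpha+\{\alpha\wedge\alpha\}_*).
\end{align*}
Poisson families are shifted by the same formula. An {\em equivalence} from
$F'$ to $F$ is a pair $(\psi,\alpha)$, where $\psi=\mathrm{id}+O(\lambda)$ is
a series of fibrewise differential operators that carries $F'$ to the shift
of $F$ by $\alpha$. We call $\alpha \bmod\lambda$ its classical part.
Equivalences can be composed and inverted, and classical parts add.

\begin{prop}\label{prop:K}
Given a splitting, the Kontsevich formality morphism associates with each
Poisson family a quantum family $K(\pi,D,c)=(*,\D,C)$ that reduces to it
modulo $\lambda$. It has the following properties.
\begin{enumerate}
\item[(a)] $K$ commutes with pull-backs, and with isomorphisms that preserve
the splittings.
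\item[(b)] Adding a closed scalar $2$-form to $c$ adds the same form to $C$.
\item[(c)] Suppose that the splitting is given by coordinates $(y_1,y_2,z)$
in which $\pi=\partial_{y_1}\wedge\partial_{y_2}+\pi'$, where $\pi'$ involves
only the variables $z$. Suppose that $D-d$ takes values in linear vector
fields and that $c$ does not depend on $z$. Then $\D=D$ and $C=c$, and
functions of $y_1,y_2$ multiply by the Moyal rule.
\end{enumerate}
\end{prop}

\begin{proof}
The construction is that of \cite{Se,CFT}. Locally write $D=d+Z$. Up to
constant factors fixed by the conventions, $\lambda\pi$, $Z$ and
$\lambda^{-1}c$ are the components of a Maurer--Cartan element of the Lie
algebra of forms on $B$ with values in formal polyvector fields. Apply the
$L_\infty$-morphism $(U_n)$ of \cite{K1}. For degree reasons each term of
the image contains, besides $\lambda\pi$, either at most two $Z$'s or one
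$\lambda^{-1}c$. So the image is defined, and its components are $*$, $\D-d$
and $\lambda^{-1}C$. The $U_n$ are equivariant under linear maps, and for
$n\geq2$ they vanish if one argument is a linear vector field
\cite[\S7]{K1}. Hence the local constructions agree, and (a) holds.

A Kontsevich graph has weight zero if it has a double edge. It also has
weight zero if the $2n$ edges leaving some set of $n\geq1$ bivector vertices
all end in that set, since these $n$ points have a configuration space of
dimension $2n-2$. No edge can end at a scalar, so (b) follows. In (c), the
only term containing $Z$ is $U_1(Z)=Z$. When we compute $C$, or the product
of two functions of $y$, an edge leaving a vertex $\pi'$ can only end at
another such vertex. So $\pi'$ does not contribute, and the product is
Moyal's. In the computation of $C$, both edges of a vertex
$\partial_{y_1}\wedge\partial_{y_2}$ would have to end at $c$. Therefore $C=c$.
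\end{proof}

\begin{lem}\label{lem:homotopy}
Let $F$ be a quantum family on the pull-back of $\O$ to $B\times[0,1]$, and
let $r$ be the coordinate of $[0,1]$. Assume that
$\D_{\partial_r}=\partial_r+O(\lambda)$, where the higher terms are
fibrewise differential operators. Then there is a canonical equivalence from
$F|_{r=1}$ to $F|_{r=0}$. It commutes with pull-backs in $B$, and its
classical part is $\int_0^1\iota_{\partial_r}C\,dr \bmod\lambda$.
\end{lem}

\begin{proof}
Parallel transport in the direction $r$ is defined order by order in
$\lambda$. After applying it, $*$ does not depend on $r$, and we can write
$\D=dr\,\partial_r+\D_r$ and $C=C_r+dr\wedge\zeta_r$. The equations of a
family give $\partial_r\D_r=\{\zeta_r,\cdot\}_*$ and
$\partial_rC_r=\D_r\zeta_r$. Hence $(*,\D_r,C_r)$ is the shift of
$(*,\D_0,C_0)$ by $\int_0^r\zeta_{r'}\,dr'$.
\end{proof}

\subsection{The Kontsevich star product}\label{sec:kontsevich}

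The jet bundle of a Poisson manifold $X$ is a Poisson family $(\pi,D,0)$.
A star product on $X$ and a closed form $\beta\in\lambda\Omega^2(X)[[\lambda]]$
give a quantum family $(*,D,\beta)$ on the same bundle. We use the global
form of Kontsevich's product due to Cattaneo, Felder and Tomassini.

\begin{thm}[{\cite[\S4]{CFT}}]\label{thm:CFT}
For any splitting of $\Jet_X$ and any closed
$\beta\in\lambda\Omega^2(X)[[\lambda]]$, there is a star product on $X$ such
that $(*,D,\beta)$ is equivalent to $K(\pi,D,0)$, with classical part zero.
\end{thm}

Indeed, one first finds a shift that makes the curvature equal to $\beta$,
and then conjugates the resulting flat connection to $D$. Both steps are
recursions in $\lambda$ that use only the acyclicity of $D$ in positive
degrees, and they apply to every $\beta$.

We call any product with this property a {\em Kontsevich star product with
twist $\beta$}. If no twist is mentioned, then $\beta=0$. On a symplectic
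manifold, with formal Darboux coordinates as splitting, this is Fedosov's
construction \cite{Fe}, and varying $\beta$ gives all star products up to
equivalence. On $\Geh^*$, with linear coordinates, the untwisted product is
equivalent to the Gutt star product \cite{Di}.

Let $X^\aff\to X$ be the bundle of all splittings. Over $X^\aff$ we join the
tautological splitting to the chosen one by a line segment, and apply
Lemma \ref{lem:homotopy}. Together with Theorem \ref{thm:CFT}, this gives an
equivalence
\begin{align}
E_X:\ (*,D,\beta)\longrightarrow K(\pi,D,0)\quad\text{over }X^\aff,
\label{eq:E}
\end{align}
with classical part zero, where $K$ is now formed with the tautological
splitting. We fix $E_X$ once and for all.

The space $X^\aff$, like the space $\B$ below, is the limit of a tower of
affine bundles. As usual, each Taylor coefficient of a smooth object on such
a space locally comes from a finite stage of the tower.

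\section{Existence of quantum moment maps}

In this section $M$ is a Hamiltonian $\Gamma$-space with moment map
$J:M\to P$. We take a Kontsevich star product on $P$, and a Kontsevich star
product on $M$ whose twist $\beta$ satisfies
\begin{align}
t^*\beta-s^*\beta=d\theta\quad\text{for some }
\theta\in\lambda\Omega^1(\G)[[\lambda]]. \label{eq:beta}
\end{align}
The main case is $\beta=0$.

\subsection{Definition of quantum moment maps}

\begin{defi}
A quantum moment map is a homomorphism of unital $\R[[\lambda]]$-algebras
$\Phi:A_P\to A_M$ such that $\Phi=J^*+O(\lambda)$.
\end{defi}

No invariance of $*$ is required, unlike in \cite{Xu,Ha}. The derivations
$\{\Phi(u),\cdot\}_*$ deform the classical infinitesimal action.

A differential operator along $J$ is a map that locally has the form
$u\mapsto\sum_I S_I\,J^*(\partial^Iu)$, with $S_I$ smooth functions on $M$.
An {\em approximation of order $k$} is a series $\Phi=J^*+O(\lambda)$ of such
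operators such that $\Phi(1)=1$ and
\begin{align*}
\Phi(u)*\Phi(v)-\Phi(u*v)=\lambda^k\Delta(u,v)+O(\lambda^{k+1}).
\end{align*}
Its {\em obstruction} is $\kappa(u,v)=\Delta(u,v)-\Delta(v,u)$. Thus
\begin{align}
\{\Phi(u),\Phi(v)\}_*-\Phi(\{u,v\}_*)=\lambda^{k-1}\kappa(u,v)+O(\lambda^k).
\label{eq:kappa}
\end{align}
The next lemma is standard deformation theory; compare \cite{Bo}.

\begin{lem}\label{lem:HKR}
Let $\Phi$ be an approximation of order $k\geq1$.
\begin{enumerate}
\item[(a)] $\kappa$ is a section of $\Lambda^2J^*TP$. If $\kappa=0$, we can
change $\Phi_k$ so as to obtain an approximation of order $k+1$.
\item[(b)] If $k\geq2$ and $\xi$ is a section of $J^*TP$, then
$\Phi-\lambda^{k-1}\xi$ is an approximation of order $k$ with obstruction
$\kappa-d_J\xi$.
\end{enumerate}
Moreover, the coefficients of any quantum moment map are differential
operators along $J$.
\end{lem}

\begin{proof}
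By associativity, $\Delta$ is a Hochschild cocycle. The multidifferential
cochains along $J$ are the sections of the pull-back of the complex of
bundles of multidifferential operators on $P$. By the
Hochschild--Kostant--Rosenberg theorem this complex splits, and
skew-symmetrization identifies its cohomology with $\Lambda^\bullet TP$. This
gives (a). The correction kills constants because $\Delta(1,\cdot)=0$.

In (b), the change of the defect has no term of order $k-1$, since $\xi$ is a
derivation, and the term quadratic in $\xi$ has order $2k-2\geq k$. The new
obstruction is read off from (\ref{eq:kappa}).

Finally, let $\Phi$ be a quantum moment map whose coefficients of order less
than $k$ are differential. The coboundary of $\Phi_k$ is a symmetric
bidifferential cocycle, hence the coboundary of a differential operator.
That operator differs from $\Phi_k$ by a derivation, so $\Phi_k$ is
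differential.
\end{proof}

\subsection{Jets of Lagrangian bisections}

Let $\B$ be the space of quadruples $(\sigma,m,e_P,e_M)$, where $m\in M$,
$\sigma$ is the infinite jet at $x=J(m)$ of a local Lagrangian bisection of
$\Gamma$, and $e_P,e_M$ are splittings at $x$ and $m$. We define
\begin{align*}
p:\B\to\G,\qquad p(\sigma,m,e_P,e_M)=(\sigma(x),m),
\end{align*}
and write $s,t$ also for $s\circ p$ and $t\circ p$. For $X=P$ or $M$, there
are two maps $s_X,t_X:\B\to X^\aff$, given by $e_X$ and by its image under
$\sigma$. Let $\O_X$ be the pull-back of $\Jet_X$ by $s_X$. The action of
$\sigma$ gives isomorphisms
\begin{align*}
\sigma^*:t_X^*\Jet_X\longrightarrow\O_X
\end{align*}
that commute with $J^*$ and preserve the splittings.

The fibres of $p$ need not be simply connected. Suppose $\pi_P(x)\neq0$, and
choose functions $y_1,y_2$ vanishing at $x$, with $\{y_1,y_2\}=1$ near $x$.
We use the same letters for their pull-backs to $M$. By the splitting
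theorem \cite{We}, we can complete them, both on $P$ and on $M$, to centred
coordinates $(y_1,y_2,z)$ in which the Poisson structure has the form in
Proposition \ref{prop:K}(c). Let $e_P,e_M$ be the splittings given by these
coordinates, and put $q=(y_1^2+y_2^2)/2$. Near the unit $1_x$, the flow of
$t^*q$ is a rotation of period $2\pi$. Hence
\begin{align}
\tau\longmapsto(\text{jet of }\exp(\tau dq),\ m,\ e_P,\ e_M),
\qquad\tau\in\R/2\pi\mathbb Z, \label{eq:maslov}
\end{align}
is a loop in $p^{-1}(1_m)$. We call it a {\em Maslov loop}. Along it,
$\sigma^*$ is the linear map $\rho_\tau=\exp(\tau\{q,\cdot\})$, so $s_X$ and
$t_X$ are the same constant map.

\begin{lem}\label{lem:fibres}
The map $p$ is a surjective submersion with connected fibres, and $\sigma$
acts by Poisson jets on every Hamiltonian $\Gamma$-space. Any loop in a
fibre of $p$ can be deformed, through such loops in the same $s$-fibre, to
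a constant loop or a multiple of a Maslov loop.
\end{lem}

The proof is in Appendix A. For a section $\xi$ of $\Lambda^kJ^*TP$, we
denote by $\xi_t:\Lambda^k\O_P\to\O_M$ its jet at the target, transported
by $\sigma^*$.

\begin{lem}\label{lem:gamma}
There are $\gamma\in\Omega^1(\B,\O_P)$ and a closed scalar $2$-form $\varpi$
on $\B$ such that, with $\gamma_P=\gamma$ and $\gamma_M=J^*\gamma$,
\begin{align}
\sigma^*D(\sigma^*)^{-1}=D+\{\gamma_X,\cdot\},\qquad
D\gamma_X+\{\gamma_X\wedge\gamma_X\}=\varpi\qquad(X=P,M). \label{eq:MC}
\end{align}
For sections $\xi$ of $J^*TP$ and $\kappa$ of $\Lambda^2J^*TP$ we have, along
the $s$-fibres,
\begin{align}
\xi_t(\gamma)|_0=-p^*\vec\xi,\qquad
\kappa_t(\gamma\wedge\gamma)|_0=p^*\vec\kappa. \label{eq:solder}
\end{align}
\end{lem}

\begin{proof}
To any finite order, a tangent vector $Y$ of $\B$ is represented by a smooth
family of local Lagrangian bisections $\sigma_\tau$, base points and
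splittings. The velocity of $\sigma_0^{-1}\sigma_\tau$ at $\tau=0$ is a
section of $T^*P$. It is closed because the bisections are Lagrangian. Write
it as $df$ with $f(x)=0$, and define
\begin{align}
\gamma(Y)=-(\text{jet of }f\text{ at }x). \label{eq:defgamma}
\end{align}
For a function $v$ on any Hamiltonian $\Gamma$-space, the derivative of
$\sigma_\tau^*v$ at $\tau=0$ is $\{J^*f,\sigma_0^*v\}$. So $\sigma^*(jv)$ is
parallel for $D+\{J^*\gamma,\cdot\}$. This proves the first equation of
(\ref{eq:MC}).

Apply the same argument to the Hamiltonian space $(\Gamma,t)$ at the point
$1_x$. It shows that $D+\{t^*\gamma,\cdot\}$ is a smooth flat connection.
Since $\Gamma$ is symplectic and $t$ is a submersion, $\gamma$ is smooth and
$D\gamma+\{\gamma\wedge\gamma\}$ is a scalar form $\varpi$. It is closed by
the Bianchi identity. Applying $J^*$ gives the second equation for $M$.

If $Y$ is tangent to an $s$-fibre, then $p_*Y$ is the left translate of
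$X_{t^*f}(1_x)$ by $\sigma_0$. This vector is $X_{t^*h}$, where
$\sigma_0^*h=f$, and (\ref{eq:solder}) follows.
\end{proof}

\subsection{Quantization of the Maurer--Cartan form}

The bundles $t_X^*\Jet_X[[\lambda]]$ and $\O_X[[\lambda]]$ carry the jets of
the star product of $X$.

\begin{prop}\label{prop:qMC}
For $X=P,M$ there are algebra isomorphisms
$\hat\sigma_X:t_X^*\Jet_X[[\lambda]]\to\O_X[[\lambda]]$ and forms
$\hat\gamma_X\in\Omega^1(\B,\O_X)[[\lambda]]$ that reduce to $\sigma^*$ and
$\gamma_X$ modulo $\lambda$ and satisfy
\begin{align}
\hat\sigma_XD\hat\sigma_X^{-1}=D+\{\hat\gamma_X,\cdot\}_*,\qquad
D\hat\gamma_X+\{\hat\gamma_X\wedge\hat\gamma_X\}_*=\varpi. \label{eq:qMC}
\end{align}
Along a Maslov loop, identify the fibres with the Kontsevich algebras in the
coordinates $(y_1,y_2,z)$ by means of $E_X$. Then $\hat\sigma_X=\rho_\tau$
and $\hat\gamma_X=-q\,d\tau$.
\end{prop}

\begin{proof}
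Pull the Poisson family $(\pi,D,-\varpi)$ back to $\B\times[0,1]$ and shift it
by $r\gamma_X$. The result is
\begin{align*}
\bigl(\pi,\ D+r\{\gamma_X,\cdot\},\
-\varpi+rD\gamma_X+r^2\{\gamma_X\wedge\gamma_X\}+dr\wedge\gamma_X\bigr).
\end{align*}
By (\ref{eq:MC}), $\sigma^*$ identifies its restriction to $r=1$ with
$t_X^*(\pi,D,0)$. Apply $K$ and Lemma \ref{lem:homotopy}, and compose at the
two ends with the pull-backs of (\ref{eq:E}). In view of Proposition
\ref{prop:K}(b), we obtain an equivalence with classical part $\gamma_X$,
\begin{align*}
(*,D,t_X^*\beta_X)\longrightarrow(*,D,s_X^*\beta_X-\varpi),
\end{align*}
where $\beta_P=0$ and $\beta_M=\beta$. We take its two components as
$\hat\sigma_X$ and $\hat\gamma_X$. They satisfy (\ref{eq:qMC}) with
$\varpi+t_X^*\beta_X-s_X^*\beta_X$ in place of $\varpi$. For $X=M$ we subtract
the scalar form $p^*\theta$ from $\hat\gamma_M$, which removes the extra term
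by (\ref{eq:beta}).

The construction commutes with restriction to a Maslov loop. There $p$ and
$s_X=t_X$ are constant. So $p^*\theta$ and the shifts coming from $E_X$ vanish,
and the isomorphisms coming from $E_X$ at the two ends coincide. The family
above satisfies the hypotheses of Proposition \ref{prop:K}(c), with
$\gamma_X=-q\,d\tau$. Hence the parallel transport in Lemma \ref{lem:homotopy}
is trivial, and the shift is exactly $\gamma_X$.
\end{proof}

The pair $(\hat\sigma_M,\hat\gamma_M)$ can be changed by gauge
transformations. The sections of $\lambda\O_M[[\lambda]]$ form a
pronilpotent Lie algebra under $\{\ ,\ \}_*$. A section $a$ acts on
$1$-forms by
\begin{align*}
a\cdot\alpha=e^{\ad a}\alpha-\frac{e^{\ad a}-1}{\ad a}\,Da,\qquad
\ad a=\{a,\cdot\}_*.
\end{align*}
Since $\varpi$ is a scalar, the pair
$(e^{\ad a}\hat\sigma_M,\ a\cdot\hat\gamma_M)$ again satisfies
(\ref{eq:qMC}). We call any such pair a {\em gauge}.

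\subsection{Vanishing of the obstructions}

Let $\Phi$ be an approximation and $\varphi:J^*\Jet_P[[\lambda]]\to
\Jet_M[[\lambda]]$ the induced map of jets. In a given gauge we put
\begin{align*}
\varphi_t=\hat\sigma_M\circ t^*\varphi\circ\hat\sigma_P^{-1},\qquad
\delta=\hat\gamma_M-\varphi_t(\hat\gamma_P).
\end{align*}
Then $\varphi_t=J^*+O(\lambda)$ and $\delta=O(\lambda)$, and a change of gauge
replaces $\delta$ by $a\cdot\delta$. Since $\varphi$ commutes with $D$, we have
\begin{align}
(D+\{\hat\gamma_M,\cdot\}_*)\circ\varphi_t
=\varphi_t\circ(D+\{\hat\gamma_P,\cdot\}_*). \label{eq:flat}
\end{align}

\begin{defi}
An approximation of order $k\geq2$ is called equivariant if
$\delta=O(\lambda^{k-1})$ in some gauge.
\end{defi}

In the next three lemmas, $\Phi$ is an equivariant approximation of order
$k$ with obstruction $\kappa$. We fix a gauge in which
$\delta=\lambda^{k-1}\varepsilon+O(\lambda^k)$. Let $\eta$ be the restriction
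of the scalar $1$-form $\varepsilon|_0$ to the $s$-fibres of $\B$.

\begin{lem}\label{lem:structure}
We have $D\varepsilon=\kappa_t(\gamma\wedge\gamma)$, and hence
$d_s\eta=p^*\vec\kappa$. For $u\in C^\infty(P)$, let $\bar u$ be its jet at the
source. Then the $1$-form
\begin{align}
\kappa_t(\bar u,\gamma)+\{J^*\bar u,\varepsilon\} \label{eq:exact}
\end{align}
is $D$-exact.
\end{lem}

\begin{proof}
By (\ref{eq:qMC}), $(D+\{\hat\gamma_X,\cdot\}_*)\hat\gamma_X
=\varpi+\{\hat\gamma_X\wedge\hat\gamma_X\}_*$. Apply $\varphi_t$ to this
equation for $P$ and subtract it from the equation for $M$. The two scalars
$\varpi$ cancel. Using (\ref{eq:flat}) and (\ref{eq:kappa}), we obtain modulo
$\lambda^k$
\begin{align*}
D\delta+\{\hat\gamma_M,\delta\}_*
&\equiv\{\hat\gamma_M\wedge\hat\gamma_M\}_*
-\{(\hat\gamma_M-\delta)\wedge(\hat\gamma_M-\delta)\}_*
+\lambda^{k-1}\kappa_t(\gamma\wedge\gamma)\\
&=\{\hat\gamma_M,\delta\}_*-\{\delta\wedge\delta\}_*
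+\lambda^{k-1}\kappa_t(\gamma\wedge\gamma).
\end{align*}
Since $\{\delta\wedge\delta\}_*=O(\lambda^{2k-2})$, this is the first
equation. The second follows from (\ref{eq:solder}), because $D=d$ along the
$s$-fibres. Next, $D\bar u=0$, so (\ref{eq:flat}) gives
\begin{align*}
D\varphi_t(\bar u)
&=\varphi_t(\{\hat\gamma_P,\bar u\}_*)
-\{\varphi_t(\hat\gamma_P)+\delta,\varphi_t(\bar u)\}_*\\
&=-\lambda^{k-1}\bigl(\kappa_t(\gamma,\bar u)+\{\varepsilon,J^*\bar u\}\bigr)
+O(\lambda^k).
\end{align*}
As $D$ does not depend on $\lambda$, the coefficient of $\lambda^{k-1}$ in
$\varphi_t(\bar u)$ is a primitive of (\ref{eq:exact}).
\end{proof}

\begin{lem}\label{lem:descent}
There are a $1$-form $\eta^\flat$ along the $s$-fibres of $\G$ and a function
$f$ on $\B$ such that $\eta=p^*\eta^\flat+d_sf$. In particular,
$d_s\eta^\flat=\vec\kappa$.
\end{lem}

\begin{proof}
We first show that the integral of $\eta$ over a Maslov loop is zero. We use
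the identifications of Proposition \ref{prop:qMC}, and write $\varphi$ for the
map on the fibre at $m$.

Suppose that $\varphi(y_i)=y_i+\lambda^jv_i+O(\lambda^{j+1})$ with
$1\leq j\leq k-2$. Since $\{y_1,y_2\}_*=1$, Equation (\ref{eq:kappa}) gives
$\partial_{y_1}v_1+\partial_{y_2}v_2=0$. So there is a formal power series
$b$ with $\{b,y_i\}=-v_i$, and composing $\varphi$ with $e^{\ad\lambda^jb}$
raises $j$. After at most $k-2$ steps we find $a=O(\lambda)$ such that
$\varphi'=e^{\ad a}\varphi$ satisfies
$\varphi'(y_i)=y_i+\lambda^{k-1}v_i+O(\lambda^k)$. Now
$q=(y_1*y_1+y_2*y_2)/2$ on both sides, and $\varphi'$ is multiplicative modulo
$\lambda^k$. Hence
\begin{align*}
\varphi'(q)=q+\lambda^{k-1}(y_1v_1+y_2v_2)+O(\lambda^k).
\end{align*}

Over the loop, change the gauge of Proposition \ref{prop:qMC} by the periodic
section $\rho_\tau(a)$. This section is parallel for
$D+\{\hat\gamma_M,\cdot\}_*$, so $\hat\gamma_M=-q\,d\tau$ is unchanged, while
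$\varphi_t$ becomes $\rho_\tau\varphi'\rho_\tau^{-1}$. In this gauge
\begin{align*}
\delta=\rho_\tau(\varphi'(q)-q)\,d\tau
=\lambda^{k-1}\rho_\tau(y_1v_1+y_2v_2)\,d\tau+O(\lambda^k),
\end{align*}
and the leading coefficient vanishes at the origin. In any gauge in which
$\delta=O(\lambda^{k-1})$, the logarithm of the holonomy of $\delta$ is
$-\oint\delta$ modulo $\lambda^k$. Here the holonomy is taken in the
prounipotent group of the Lie algebra $\lambda\O_M[[\lambda]]$. A change of
gauge conjugates it, and conjugation does not affect this leading term.
Therefore $\oint\eta=0$.

The form $d_s\eta=p^*\vec\kappa$ vanishes on any surface whose image under $p$
is a curve. By Lemma \ref{lem:fibres} and Stokes' theorem, $\eta$ is thus exact
on every fibre of $p$. Take local sections $r_i$ of $p$ and a subordinate
partition of unity $\chi_i$ on $\G$, and put
\begin{align*}
f(b)=\sum_i\chi_i(p(b))\int_{r_i(p(b))}^b\eta,\qquad b\in\B,
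\end{align*}
where the paths lie in the fibre of $p$. This function is smooth, since such a
path can be deformed smoothly with its end points. Both $\eta-d_sf$ and its
differential vanish when contracted with a vector tangent to a fibre of $p$.
The fibres are connected, so $\eta-d_sf$ is a pull-back.
\end{proof}

\begin{lem}\label{lem:periods}
Let $g\in\G$ and let $R_g:s^{-1}(t(g))\to s^{-1}(s(g))$ be the right
translation. Then $R_g^*\eta^\flat-\eta^\flat$ is exact on $s^{-1}(t(g))$.
\end{lem}

\begin{proof}
For $u\in C^\infty_c(P)$, consider the flow
\begin{align*}
(\sigma,m)\longmapsto(\sigma\exp(-\tau du),\ \exp(\tau du)m)
\end{align*}
on $\B$, where the splittings are transported by $\exp(\tau du)$. It maps
$s$-fibres to $s$-fibres, and on each of them it covers a right translation
of $\G$. Its generator $Y$ satisfies $s_*Y=X_{J^*u}$ and, by
(\ref{eq:defgamma}), $\gamma(Y)=\bar u-\bar u|_0$. In local coordinates $m^i$
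on $M$, Equation (\ref{eq:D}) and Lemma \ref{lem:structure} give
\begin{align*}
d(\varepsilon|_0)=\kappa_t(\gamma\wedge\gamma)|_0
+\sum_i dm^i\wedge\frac{\partial\varepsilon}{\partial w^i}\Big|_0.
\end{align*}
Contract with $Y$ and restrict to the $s$-fibres. The right-hand side becomes
the value at the origin of (\ref{eq:exact}), which is $d_s$-exact. By Cartan's
formula, the flow preserves the integrals of $\eta$ over loops in $s$-fibres.

Loops in the $s$-fibres of $\G$ lift to loops in $\B$ by Lemma
\ref{lem:fibres}. So the right translations covered by these flows preserve the
periods of $\eta^\flat$. Every right translation is a product of such
translations, because $\Ham$ is transitive on the $s$-fibres.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a symplectic groupoid over $P$ with connected source fibres, and
let $M$ be a Hamiltonian $\Gamma$-space with moment map $J$. Assume that the
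action is proper or, more generally, that $H^2_d(\Gamma\ltimes M)=0$. Then, for
any Kontsevich star products on $P$ and $M$, there is a quantum moment map
\begin{align*}
\Phi=J^*+\sum_{j\geq1}\lambda^j\Phi_j:\ A_P\longrightarrow A_M,
\end{align*}
where the $\Phi_j$ are differential operators along $J$. The same holds if the
product on $M$ has a twist $\beta$ such that $s^*\beta$ and $t^*\beta$ are
cohomologous on $\Gamma\ltimes M$.
\end{thm}

\begin{proof}
Since $J$ is a Poisson map, $J^*$ is an approximation of order $1$ with zero
obstruction. Lemma \ref{lem:HKR}(a) gives an approximation of order $2$, which is
equivariant because $\delta=O(\lambda)$.

Let $\Phi$ be an equivariant approximation of order $k\geq2$. By Lemma
\ref{lem:periods} we can define a smooth function of composable arrows of $\G$ by
\begin{align*}
c(h,g)=\int_{1_{t(g)}}^h(R_g^*\eta^\flat-\eta^\flat),
\end{align*}
where the path lies in $s^{-1}(t(g))$. The identity
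$R_{gg'}^*\eta^\flat-\eta^\flat=R_g^*(R_{g'}^*\eta^\flat-\eta^\flat)
+(R_g^*\eta^\flat-\eta^\flat)$ yields
\begin{align*}
c(h,gg')=c(hg,g')-c(g,g')+c(h,g).
\end{align*}
So $c$ is a differentiable $2$-cocycle. By hypothesis, or by Theorem
\ref{thm:crainic} in the proper case, $c(h,g)=b(hg)-b(h)-b(g)$ for some
$b\in C^\infty(\G)$. Differentiating in $h$, we see that $\eta^\flat-d_sb$ is
right-invariant. Hence it equals $\vec\xi$ for a section $\xi$ of $J^*TP$, and
$d_J\xi=\kappa$ by Lemma \ref{lem:descent}.

Replace $\Phi$ by $\Phi-\lambda^{k-1}\xi$. This is again an equivariant
approximation of order $k$, and its obstruction is zero by Lemma
\ref{lem:HKR}(b). The form $\varepsilon$ is replaced by
$\varepsilon'=\varepsilon+\xi_t(\gamma)$. Lemma \ref{lem:structure}, applied to
the new approximation, gives $D\varepsilon'=0$. By (\ref{eq:solder}), the
restriction of $\varepsilon'|_0$ to the $s$-fibres is
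\begin{align*}
\eta-p^*\vec\xi=d_s(f+p^*b).
\end{align*}
By Lemma \ref{lem:poincare} in Appendix B, $\varepsilon'=Da$ for a section $a$
of $\O_M$. After the gauge transformation by $\lambda^{k-1}a$ we have
$\delta=O(\lambda^k)$. Finally we correct $\Phi_k$ by Lemma \ref{lem:HKR}(a),
which does not change $\delta$ modulo $\lambda^k$.

We have obtained an equivariant approximation of order $k+1$ that agrees with the
previous one modulo $\lambda^{k-1}$. The $\lambda$-adic limit of these
approximations is a quantum moment map.
\end{proof}

\remark\ For the map constructed in this proof, and for every $k$, there is a gauge
in which $\delta=O(\lambda^k)$. We call a quantum moment map with this property
{\em equivariant}.

\subsection{Properties of $\Phi$}

In this subsection we also assume $H^1_d(\G)=0$, which holds for proper actions.

\begin{lem}\label{lem:H1}
Let $\xi$ be a section of $J^*TP$ such that $\vec\xi$ is exact on each $s$-fibre.
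Then there is $f\in C^\infty(M)$ such that $\xi(u)=\{J^*u,f\}$ for all $u$.
\end{lem}

\begin{proof}
Let $b$ be the primitive of $\vec\xi$ that vanishes on the units. It is smooth, and
$b(hg)=b(h)+b(g)$ by right invariance. Hence $b=t^*f-s^*f$ for some $f$, and we
differentiate along $X_{t^*u}$.
\end{proof}

\begin{thm}\label{thm:unique}
Assume that the first de Rham cohomology of each $s$-fibre of $\G$ vanishes. If
$\Phi$ and $\Phi'$ are quantum moment maps, then there is an invertible $v\in A_M$
such that $\Phi'(u)=v*\Phi(u)*v^{-1}$ for all $u$.
\end{thm}

\begin{proof}
Suppose $\Phi'=\Phi+\lambda^j\xi+O(\lambda^{j+1})$ with $j\geq1$. Since both maps
preserve products and brackets, $\xi$ is a derivation and $d_J\xi=0$. So $\vec\xi$
is closed, hence exact, on each $s$-fibre. Take $f$ as in Lemma \ref{lem:H1}.
Conjugation by $e^{-f}$ if $j=1$, or by $1-\lambda^{j-1}f$ if $j>1$, makes $\Phi$
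agree with $\Phi'$ modulo $\lambda^{j+1}$. The product of the successive
conjugating elements converges.
\end{proof}

\begin{thm}\label{thm:commutant}
Let $\Phi$ be an equivariant quantum moment map, and let $A'$ be the commutant of
$\Phi(A_P)$ in $A_M$. Then $A'$ is a formal deformation of the Poisson algebra
$C^\infty(M)^\Gamma$ of invariant functions. That is, $A'/\lambda A'=
C^\infty(M)^\Gamma$, and $A'\cong C^\infty(M)^\Gamma[[\lambda]]$ as an
$\R[[\lambda]]$-module.
\end{thm}

\begin{proof}
The algebra $A'$ is closed, it satisfies $A'\cap\lambda A_M=\lambda A'$, and the
classical parts of its elements are invariant. So it is enough to lift each
invariant function to $A'$. Suppose that a lift $F$ satisfies
\begin{align*}
\{\Phi(u),F\}_*=\lambda^j\xi(u)+O(\lambda^{j+1}).
\end{align*}
This holds with $j=1$ for any lift. Since $\Phi$ is a homomorphism, $\xi$ is a
derivation. Choose a gauge in which $\delta=O(\lambda^{j+1})$, and put
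$\bar F=\hat\sigma_M(t^*jF)$. By (\ref{eq:qMC}),
\begin{align*}
D\bar F=-\{\hat\gamma_M,\bar F\}_*=-\lambda^j\xi_t(\gamma)+O(\lambda^{j+1}).
\end{align*}
By (\ref{eq:solder}), $p^*\vec\xi$ is $d_s$-exact. Since loops lift to $\B$, the
form $\vec\xi$ is exact on each $s$-fibre. With $f$ as in Lemma \ref{lem:H1}, we
replace $F$ by $F-\lambda^jf$. This raises $j$, and the corrections converge.
\end{proof}

\section{Functoriality and star products on symplectic leaves}

\subsection{Functoriality}

A Poisson manifold is of {\em strong proper type} if it has a proper symplectic
groupoid with simply connected source fibres \cite{CFMT}. Duals of compact
semisimple Lie algebras and symplectic manifolds with finite fundamental group are
the simplest examples.

\begin{thm}\label{thm:functor}
Let $P$ be of strong proper type and let $M$ be any Poisson manifold. Every complete
Poisson map $M\to P$ has a quantization $A_P\to A_M$, which is unique up to an inner
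automorphism of $A_M$. In particular this holds for every Poisson map if $M$ is
compact.

Hence $P\mapsto A_P$ is a contravariant functor from Poisson manifolds of strong
proper type and complete Poisson maps to $\R[[\lambda]]$-algebras and homomorphisms
modulo inner automorphisms.
\end{thm}

\begin{proof}
A complete Poisson map comes from a Hamiltonian action, and every action of a proper
groupoid is proper. So Theorems \ref{thm:main} and \ref{thm:unique} apply. A composite
of complete Poisson maps is complete, and it is quantized by the composite of their
quantizations. Functoriality follows from uniqueness.
\end{proof}

The next corollary applies to Morita equivalences of Poisson manifolds with Hausdorff
symplectic groupoids, and answers the question of \cite{Xu} for them.

\begin{cor}
Let $M$ be symplectic and the action free and proper. Assume that $J$ is surjective
with connected fibres. Then $A_P$ and a formal deformation of $C^\infty(M/\Gamma)$
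embed in $A_M$ as mutual commutants.
\end{cor}

\begin{proof}
Take an equivariant $\Phi$, which is injective because $J^*$ is, and take $A'$ as in
Theorem \ref{thm:commutant}. The map $J$ is a submersion, and the Hamiltonian vector
fields of invariant functions span $\ker dJ$. If $F$ commutes with $A'$, its classical
part is therefore of the form $J^*u$. We repeat the argument with $(F-\Phi(u))/\lambda$,
and so on, and obtain $F\in\Phi(A_P)$.
\end{proof}

\subsection{Structure theory}

Let $L\subset P$ be a closed embedded Poisson submanifold. It is a union of leaves, and
it is a Hamiltonian $\Gamma$-space whose moment map is the inclusion. If $L$ is the leaf
through $x$, then $\Gamma\ltimes L$ is the gauge groupoid of the principal bundle
$t:s^{-1}(x)\to L$, whose structure group is the isotropy group $\Gamma_x$. In this case
the action is proper exactly when $\Gamma_x$ is compact. The pull-backs of this bundle by
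$s$ and $t$ are isomorphic. So (\ref{eq:beta}) holds whenever the coefficients of $\beta$
represent real characteristic classes of the bundle.

\begin{thm}\label{thm:structure}
Assume that $\Gamma$ acts properly on $L$. For any Kontsevich star product on $L$ whose
twist satisfies (\ref{eq:beta}), there is a quantum moment map $\Phi$, and it induces an
isomorphism
\begin{align*}
A_P/\ker\Phi\cong A_L.
\end{align*}
The ideal $\ker\Phi$ determines the star product on $L$ up to equivalence.

If $L$ is a leaf and a regular level set of Casimir functions $p_1,\ldots,p_n$, then
\begin{align*}
A_L\cong A_P/\langle\hat p_1-c_1,\ldots,\hat p_n-c_n\rangle,
\end{align*}
where $\hat p_i=p_i+O(\lambda)$ is central and $c_i=\Phi(\hat p_i)\in\R[[\lambda]]$.
\end{thm}

\begin{proof}
The map $\Phi$ exists by Theorem \ref{thm:main}, and the rest follows the argument of
\cite{Ha}. It is surjective because it is surjective modulo $\lambda$. If two quantum
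moment maps have the same kernel, they induce an isomorphism of the two star algebras of
$L$ that reduces to the identity. This isomorphism is differential by the last argument
of Lemma \ref{lem:HKR}.

Central lifts $\hat p_i$ exist by \cite[Theorem 1.2]{CFT}. Their images are central in
$A_L$, hence constant since $L$ is connected and symplectic. If $F\in\ker\Phi$, its
classical part vanishes on $L$ and has the form $\sum g_i(p_i-p_i|_L)$. We subtract
$\sum g_i*(\hat p_i-c_i)$, divide by $\lambda$ and repeat.
\end{proof}

\subsection{Examples}

Let $G$ be a compact connected Lie group. For $P=\Geh^*$ and $\Gamma=T^*G$, the second
cohomology of a coadjoint orbit $G/H$ consists of characteristic classes of $G\to G/H$.
So Theorem \ref{thm:structure} presents every star product on every orbit as a quotient
of the Gutt algebra. For regular orbits of semisimple groups this is the presentation
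found in \cite{Ha}.

For a nonlinear example, let $S$ be a symplectic manifold with a free Hamiltonian
$G$-action whose moment map $\mu$ has connected fibres. The Poisson manifold $P=S/G$ has
the proper symplectic groupoid $(S\times_\mu S)/G$; see \cite{CFMT}. Its source fibres
are the fibres of $\mu$, and no condition on their higher cohomology is needed. By Theorem
\ref{thm:main}, the Kontsevich algebra of $S/G$ embeds in $A_S$. By Theorem
\ref{thm:structure}, the same algebra maps onto the Kontsevich algebra of each reduced
space $\mu^{-1}(G\xi)/G$, for regular and singular $\xi\in\mu(S)$ alike.

\setcounter{section}{0}
\renewcommand{\thesection}{\Alph{section}}

\section*{Appendices}

\section{The space of jets of bisections}

We prove Lemma \ref{lem:fibres}. The $1$-jet of a Lagrangian bisection through $g$ is a
Lagrangian subspace of $T_g\Gamma$ transverse to $K_s=\ker ds$ and $K_t=\ker dt$. These
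subspaces form an open subset of the Lagrangian Grassmannian bundle, which meets every
fibre. The higher jets and the splittings form a tower of affine bundles over it. Hence
$p$ is a surjective submersion.

The group $\Ham$ acts on $\B$ by left multiplication of $\sigma$. Its elements are
isotopic to the identity within $\Ham$, and it permutes transitively the fibres of $p$
over each $s$-fibre. So it is enough to consider the fibre over a unit $1_m$. Apart from
the splittings, this fibre is the group $F$ of jets with $\sigma(x)=1_x$.

Let $V$ be the tangent space at $x$ of the symplectic leaf of $P$. At $1_x$, the subspaces
$K_s$ and $K_t$ are symplectically orthogonal. So $I=K_s\cap K_t$ is isotropic, and
\begin{align*}
I^\perp/I=K_s/I\oplus K_t/I\cong V\oplus\overline V,
\end{align*}
where $\overline V$ has the opposite form. A Lagrangian subspace is transverse to $K_s$
and $K_t$ if and only if it meets $I$ trivially and its reduction in $I^\perp/I$ is the
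graph of an element of $\Sp(V)$. The Lagrangian subspaces that meet $I$ trivially and
have a given reduction form an affine space. Therefore the map $F\to\Sp(V)$, given by the
action on $V$, is a tower of affine bundles. It follows that $F$ is connected, and that
it is contractible if $V=0$. If $V\neq0$, a Maslov loop maps to the full rotation of a
symplectic plane, which generates $\pi_1(\Sp(V))$. This proves the statement about loops.

Finally, each finite jet quotient of $F$ is a connected Lie group. Its Lie algebra
consists of the jets of the forms $df$, where $f$ vanishes to second order at $x$. So
every $\sigma$ agrees to any finite order with an element of $\Ham$, and hence acts by
Poisson jets. \qed

\section{A Poincar\'e lemma for jets}

\begin{lem}\label{lem:poincare}
Let $\alpha\in\Omega^1(\B,\O_M)$ satisfy $D\alpha=0$. Assume that the restriction of
$\alpha|_0$ to the $s$-fibres is $d_sf$ for a function $f$ on $\B$. Then there is a
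unique section $a$ of $\O_M$ such that $Da=\alpha$ and $a|_0=f$.
\end{lem}

\begin{proof}
By (\ref{eq:D}), a parallel section with $a|_0=0$ vanishes. This gives uniqueness, so we
may work locally. Subtracting $Df$, we may assume $f=0$. Choose coordinates $m^i$ on $M$
and vector fields $Z_i$ on $\B$ that lift $\partial/\partial m^i$ under the submersion
$s$. The equation
\begin{align*}
\sum_iw^i(Da)(Z_i)=\sum_iw^i\alpha(Z_i),\qquad a|_0=0,
\end{align*}
determines $a$ recursively in the degree in $w$, because its left-hand side is
$\sum w^iZ_ia-\sum w^i\partial a/\partial w^i$.

Put $\alpha'=\alpha-Da$, and let $\alpha'_n$ be its term of lowest degree $n$ in $w$.
Then
\begin{align*}
\sum_iw^i\alpha'_n(Z_i)=0,\qquad
\sum_idm^i\wedge\frac{\partial\alpha'_n}{\partial w^i}=0.
\end{align*}
Contracting the second equation with $\sum w^jZ_j$ and using the first, we get
$n\alpha'_n+\sum_i\alpha'_n(Z_i)\,dm^i=0$. Hence $\alpha'_n(Z_i)=0$ for all $i$. The form
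$\alpha'_n$ also vanishes along the $s$-fibres, by this equation if $n>0$ and by
hypothesis if $n=0$. Therefore $\alpha'=0$.
\end{proof}

\end{document}
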